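# COMPOSED INCLUSIONS OF SUBFACTORS: A BOUND ON GIRTH

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bisch and Haagerup proposed a sequence of principal graphs converging to the free composition of the $A_3$ and $A_4$ subfactors, and Liu proved that only three of them occur. We decide the corresponding question for every pair of finite depth subfactors: the free composition is a limit of non-free ones exactly when both sides contain a nontrivial invertible bimodule. The main step is an obstruction valid at any index. If one side has no such bimodule, then the shortest relation between the two sides has length 2, 4, 6, 8 or 12. The proof combines biunitarity with a number theoretic argument. As applications, we classify the compositions of $A_m$ and $A_n$ for $m,n$ even or infinite, and the unitary fusion categories generated by an object of dimension $2\cos(\pi/h)$ for odd $h\ge 7$.

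## 1. Introduction

Two subfactors can usually be stacked into a composed inclusion $N\subset P\subset M$ in many ways. The most generic way is the free composition of Bisch and Jones [BJ97], and all the others are quotients of it. For $R^G\subset R\subset R\rtimes H$ the compositions are governed by quotients of the group $G*H$ [BH96], and there are already uncountably many at index 6 [BNP07]. Bisch and Haagerup asked whether the free composition of $A_3$ and $A_4$ is likewise a limit of non-free ones, and wrote down candidate principal graphs. Liu showed that it is not [Liu15]; see also [IMP16]. We solve this problem for all pairs of finite depth subfactors.

**Theorem 1.1.** *Consider two finite depth subfactors with inner categories $\mathcal A$ and $\mathcal B$. Their free composition is a limit of non-free compositions if and only if both $\mathcal A$ and $\mathcal B$ contain a nontrivial invertible object. For the subfactors $A_m$ and $A_n$, this happens exactly when $m$ and $n$ are both odd.*

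Here is the terminology. Subfactors are extremal and of finite index. A *unitary tensor category* is a rigid C\*-tensor category with simple unit. Subcategories are full, and closed under tensor products, duals, sums and summands. We write $xy$ for $x\otimes y$, and $\langle x\rangle$ for the subcategory generated by $x$.

The *inner categories* of $N\subset P\subset M$ are the categories $\mathcal A$ and $\mathcal B$ of $P$–$P$ bimodules generated by the Q-systems $Q_1=L^2P\otimes_N L^2P$ and $Q_2=L^2M$. The standard invariant of the composed inclusion is determined by these Q-systems together with the category that they jointly generate. Its $k$-box space is $\operatorname{Hom}(1,(Q_1Q_2)^k)$. Conversely, every unitary tensor category generated by copies of $\mathcal A$ and $\mathcal B$ comes from a composed inclusion [BHP12], and we call it a *composition*. The free composition is a *limit* of non-free ones if, for each $k$, some non-free composition has box spaces of the free dimensions up to level $k$.

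A *letter* is a nontrivial simple object of $\mathcal A$ or of $\mathcal B$, up to isomorphism, and its *colour* records which. A *word* is a sequence of letters of alternating colours, regarded as their tensor product. The *girth* of the pair is the length of the shortest nonempty word containing $1$. It is infinite exactly for the free composition. A simple object $\tau$ is *Fibonacci* if $\tau^2\cong 1\oplus\tau$.

Outside the group case, the closest earlier result is the following.

**Theorem 1.2** (From [Liu15]). *Two Fibonacci categories have exactly four compositions, of girths $2,4,6,\infty$. A Fibonacci category and $\mathrm{Vec}(\mathbb Z/2)$ have exactly four compositions, of girths $4,8,12,\infty$.*

Our main obstruction says that these two examples already exhibit every possible girth. No assumption is made on index or depth.

**Theorem 1.3.** *Let $\mathcal A$ and $\mathcal B$ be subcategories of a unitary tensor category, and suppose that $\mathcal A$ has no nontrivial invertible objects. Then the girth is $2,4,6,8,12$ or $\infty$. Moreover:*

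- *girth $6$ requires Fibonacci objects in both $\mathcal A$ and $\mathcal B$;*
- *girth $8$ requires a nontrivial invertible object in $\mathcal B$;*
- *girth $12$ requires a Fibonacci object in $\mathcal A$ and a nontrivial invertible object in $\mathcal B$.*

The strategy resembles that of the quadruple point obstruction of Izumi, Jones, Morrison and Snyder [IJMS12, §§3–4]. They use unitarity of the connection at the first branch point to force two arms of the principal graph to have equal dimensions. This mirror symmetry gives finite depth and determines the index, and number theory then excludes long arms. Here the shortest relation plays the role of the branch point. Biunitarity forces mirror symmetries of the relation, two mirrors make it periodic, and number theory excludes the long periodic relations.

Call a nontrivial category *simple* if it has no proper nontrivial subcategory. For these categories we can list all compositions.

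**Theorem 1.4.** *Let $\mathcal A\ne\mathcal B$ be simple non-pointed subcategories of a unitary tensor category, not both Fibonacci. Then they generate either the free product $\mathcal A*\mathcal B$ or the Deligne product $\mathcal A\boxtimes\mathcal B$.*

Inside the representation category of a group this is Goursat's lemma, which was a model for the argument. For the Jones subfactors it gives the following.

**Theorem 1.5.** *Let $m,n\in\{4,6,8,\dots\}\cup\{\infty\}$, where $A_\infty$ may have any index at least $4$.*

1. *If $(m,n)\ne(4,4)$, then a composition of $A_m$ and $A_n$ is the free composition, the tensor product, or the 2-cabled Temperley-Lieb planar algebra. The last occurs exactly when the two indices agree.*
2. *If $n\ne4$, then $A_3$ and $A_n$ have exactly three compositions. With $\mathcal A$ the even part of $A_n$, they are $\mathcal A*\mathrm{Vec}(\mathbb Z/2)$, $\mathcal A\boxtimes\mathrm{Vec}(\mathbb Z/2)$ and $(\mathcal A\boxtimes\mathcal A)\rtimes\mathbb Z/2$.*

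Edie-Michell used Theorem 1.2 to classify the unitary fusion categories generated by an object of dimension $2\cos(\pi/5)$ [EM22]. We treat all larger odd Coxeter numbers. The generating object is not assumed to commute with its dual.

**Theorem 1.6.** *Let $h\ge7$ be odd, and let $\mathcal A$ be the even part of $A_{h-1}$. The unitary fusion categories generated by an object of dimension $2\cos(\pi/h)$ are exactly the crossed products*
$$\mathcal A^{\boxtimes r}\rtimes_\omega\mathbb Z/k,\qquad r\mid k,\quad \omega\in H^3(\mathbb Z/k,U(1)),$$
*where the generator of $\mathbb Z/k$ permutes the factors cyclically and $\omega$ twists the associator.*

Two questions are left open. The approximating compositions that we build for Theorem 1.1 need not have finite depth or be hyperfinite. For $m$ even and $n\ge5$ odd, we bound the girth of compositions of $A_m$ and $A_n$ but do not list them.

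We assume familiarity with Q-systems and with the classification of subfactors of index less than 4 [GHJ89]. We also use Ostrik's theorem [Ost03] that a unitary fusion category of rank two is either pointed or generated by a Fibonacci object.

## 2. Words

Below the girth, a composition looks like the free one. For the two pairs in Theorem 1.2, the observations of this section appear in [Liu15, IMP16].

**Lemma 2.1.** *A finite girth is even.*

*Proof.* A single letter does not contain $1$. Suppose that $xwy$ has odd length at least 3 and contains $1$, where $x$ and $y$ are letters. Then $x$ and $y$ have the same colour, and $yxw$ contains $1$. Decomposing $yx$ into simple objects writes $yxw$ as a sum of shorter nonempty words, one of which contains $1$. □

From now on a finite girth is written $2n$.

**Lemma 2.2.** *Let $u$ and $v$ be words. Suppose that their lengths add up to less than $2n$, or that they have length $n$ and begin with the same colour. Then $\dim\operatorname{Hom}(u,v)$ is $1$ if $u=v$ as words, and $0$ otherwise.*

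*Proof.* We have $\operatorname{Hom}(u,v)\cong\operatorname{Hom}(1,\bar uv)$. If one word is empty, or the first colours differ, then $\bar uv$ is a word of length less than $2n$ and the claim is clear.

Otherwise write $u=xu'$ and $v=yv'$, and decompose $\bar xy$. Each nontrivial summand $z$ gives a word $\bar u'zv'$ of length less than $2n$, which contributes nothing. A trivial summand occurs only if $x=y$, and then it contributes $\operatorname{Hom}(u',v')$. Induct on the length. □

A *relation* is a word $x_0x_1\cdots x_{2n-1}$ containing $1$. Rotations and conjugates of relations are relations, so we read the indices modulo $2n$. A *relator* is a string of $n$ consecutive letters of a relation. By Lemma 2.2 words of length $n$ are simple, so a relation is an isomorphism
$$x_0\cdots x_{n-1}\cong\bar x_{2n-1}\cdots\bar x_n. \tag{2.1}$$
The same lemma shows that the left side determines the letters on the right. Thus *a relator determines its relation*.

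**Lemma 2.3.** *If $\mathcal A$ and $\mathcal B$ are fusion categories, then the free composition is a limit of non-free ones if and only if there are compositions of arbitrarily large finite girth.*

*Proof.* Use the fusion rules of $\mathcal A$ and $\mathcal B$ to expand $(Q_1Q_2)^k$ as a sum of words, each of length at most $2k$. The multiplicity of the empty word is the free dimension. A composition has that dimension exactly when no other word in the expansion contains $1$. This certainly holds if the girth exceeds $2k$.

Conversely, choose $t$ so that each $Q_i^t$ contains every simple object of its category. Since $Q_1$ and $Q_2$ contain $1$, every word of length at most $L$ occurs in the expansion for $k=Lt$. So having the free dimension at that level forces the girth to exceed $L$. □

## 3. Connections

Let $S$ be a nonzero vector in $\operatorname{Hom}(1,x_0\cdots x_{2n-1})$. By (2.1), $S$ is a multiple of a unitary across every diameter. Two adjacent diameters give the two unitarity conditions of a biunitary connection with $1$-by-$1$ blocks. Comparing dimensions shows that $x_0$ and $x_n$ have the same dimension, which is the analogue of [IJMS12, Corollary 3.2]. Composing the two unitaries gives more, because $\bar x_0x_0$ decomposes into single letters and so does not lengthen the word.

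Say that a relation $(y_j)$ is *symmetric at $i$* if
$$y_{2i-j}=\bar y_j\qquad\text{for all } j\not\equiv i \pmod n.$$

**Lemma 3.1.** *Let $n\ge2$, and let $x_0u$ be a relator, where $u=x_1\cdots x_{n-1}$. For every letter $e\in\langle\bar x_0x_0\rangle$ there is a letter $e'$ with*
$$eu\cong ue'.$$
*Thus $eu$ is a relator, and its relation $e\,u\,\bar e'\,\bar u$ is symmetric at $0$. If $e^2\cong1\oplus ke$, then $e'^2\cong 1\oplus ke'$.*

*Likewise, the last letter $x_{n-1}$ of a relator may be replaced by any letter of $\langle x_{n-1}\bar x_{n-1}\rangle$, and the resulting relation is symmetric at $n-1$.*

*Proof.* Put $v=\bar x_{2n-1}\cdots\bar x_{n+1}$. Applying (2.1) to the relation and to its rotation by one letter gives
$$x_0u\cong v\bar x_n,\qquad ux_n\cong\bar x_0v.$$
Hence $\bar x_0x_0u\cong ux_n\bar x_n$, and so
$$(\bar x_0x_0)^ju\cong u(x_n\bar x_n)^j\qquad\text{for all } j.$$

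If the letter $e$ is a summand of $(\bar x_0x_0)^j$, then $eu$ is a simple summand of the right side. By Lemma 2.2, the functor $u\otimes-$ is fully faithful on the category of the colour of $x_n$. So $eu\cong ue'$ for a simple object $e'$ of that category, and $e'\neq 1$ because $eu\not\cong u$.

If $e^2\cong 1\oplus ke$, then $ue'^2\cong e^2u\cong u(1\oplus ke')$, and full faithfulness gives the fusion rule for $e'$. The statement about the last letter follows by conjugating the relation. □

We next arrange for two mirrors at once.

**Lemma 3.2.** *Let $n\ge3$, and let $x_0\cdots x_{n-1}$ be a relator whose first and last letters are not invertible. Then there are letters $e\in\langle\bar x_0x_0\rangle$ and $b$, each generating a subcategory of rank two, such that $(eb)^n$ is a relation. If $n$ is odd, then $e$ and $b$ have the same fusion rule.*

*Proof.* The categories $\mathcal D=\langle\bar x_0x_0\rangle$ and $\mathcal E=\langle x_{n-1}\bar x_{n-1}\rangle$ are nontrivial. Choose any letters $e\in\mathcal D$ and $f\in\mathcal E$. We can apply Lemma 3.1 at the two ends in either order, and both orders lead to the relator
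$$e\,x_1\cdots x_{n-2}\,f.$$
Its relation $(y_j)$ is therefore symmetric at both $0$ and $n-1$. For $0\le j\le n-3$ the two symmetries give
$$y_{j+2}=\bar y_{-j-2}=y_j.$$

In particular $e=y_2$. This letter is $x_2$ if $n\ge4$, and is $f$ if $n=3$. In either case it does not depend on the choice of $e$. So $\mathcal D$ contains only one letter, and it has rank two. The same holds for $\mathcal E$.

Put $b=x_1$. Symmetry at $n-1$ gives $y_n=\bar y_{n-2}$. If $n$ is even, then $b=y_{n-1}=f$, which generates $\mathcal E$. If $n$ is odd, then $b=\bar y_n$ is the letter $e'$ of Lemma 3.1, so it has the same fusion rule as $e$.

In both cases $e$ and $b$ are self-dual, and $y_0,\dots,y_n$ alternate between them. Symmetry at $0$ supplies the remaining letters. □

When the letters of one colour are invertible, mirrors are available only at the other colour.

**Lemma 3.3.** *Suppose that $\mathcal A$ has no nontrivial invertible objects, that $n\ge6$ is even, and that all the $\mathcal B$-letters of some relation are invertible. Then there are Fibonacci objects $\tau,c\in\mathcal A$ and an invertible letter $g\in\mathcal B$ such that $(\tau gc\bar g)^{n/2}$ is a relation.*

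*Proof.* Index the relation so that $x_0\in\mathcal A$. Put $g=x_1$, $\mathcal D=\langle\bar x_0x_0\rangle$ and $\mathcal E=\langle x_{n-2}\bar x_{n-2}\rangle$. Let $e\in\mathcal D$ and $f\in\mathcal E$ be letters.

Replace $x_0$ by $e$ using Lemma 3.1. The new relation is symmetric at $0$, so its letters in positions $-1,\dots,n-2$ form the relator $\bar g\,e\,x_1\cdots x_{n-2}$. Replace the last letter of this relator by $f$. We obtain a relation $y=y(e,f)$, symmetric at $n-2$, with
$$y_{-1}y_0\cdots y_{n-1}=\bar g\,e\,x_1\cdots x_{n-3}\,f\,\bar x_{n-3}.$$

The letters $y_1,\dots,y_{n-1}$ do not depend on $e$. Fix a letter $e_0\in\mathcal D$, and let $\mathcal D'=\langle\bar e_0e_0\rangle$, a nontrivial subcategory of $\mathcal D$. Applying Lemma 3.1 to $y(e_0,f)$ shows that $y(e,f)$ is also symmetric at $0$ whenever $e\in\mathcal D'$. For such $e$, and $-1\le j\le n-5$, we get
$$y_{j+4}=\bar y_{-j-4}=y_j.$$
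So $y_0,\dots,y_{n-1}$ repeat the pattern $e,g,c,\bar g$, where $c=x_2$.

The letter $y_4$ is $x_4$ if $n\ge8$, and is $f$ if $n=6$. Since $e=y_4$ for every letter $e\in\mathcal D'$, the category $\mathcal D'$ has rank two. Its letter $\tau$ is not invertible, so it is Fibonacci.

Symmetry at $n-2$ gives $y_n=\bar y_{n-4}$. If $4\mid n$, then $f=y_{n-2}=c$ for every choice of $f$, so $\mathcal E$ has rank two and $c$ is Fibonacci. Otherwise $c=\bar y_n$, which has the same fusion rule as $\tau$ by Lemma 3.1. In both cases $y_n$ continues the pattern, and symmetry at $0$ gives the rest of the relation. □

## 4. Cyclotomicity

We have reduced to two Fibonacci objects. They generate a fusion category with explicit fusion rules, so arithmetic can be brought in. The next statement is part of Liu's Theorem 1.2. We include a short proof by the method that Feit and Higman used for generalized polygons [FH64], in the Hecke algebra form of [KS73].

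We need two results of Ostrik about a formal codegree $f$ of a spherical fusion category of global dimension $D$.

- The algebraic integer $f$ generates a Galois invariant ideal [Ost09, Theorem 1.2].
- The ratio $D/f$ is the dimension of an object of the Drinfeld center [Ost15, Theorem 2.13]. So it is an algebraic integer in the field generated by the dimensions of the simple objects.

**Proposition 4.1** ([Liu15]). *If $\tau$ and $\sigma$ are Fibonacci objects, and $\langle\tau\rangle$ and $\langle\sigma\rangle$ have finite girth $2n$, then $n\le3$.*

*Proof.* Suppose $n\ge4$. By Lemma 2.2 and (2.1), the words of length at most $n$ give $2n$ distinct simple objects, and the two words of length $n$ are isomorphic. These objects span the fusion algebra.

Let $\phi=\frac{1+\sqrt5}{2}$ and $q=\phi^2$. The elements $\phi\tau$ and $\phi\sigma$ satisfy $(T-q)(T+1)=0$ and the braid relation of length $n$. So the fusion algebra is the Hecke algebra of the dihedral group of order $2n$ with parameter $q$, and
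$$D=(1+q)(1+q+\cdots+q^{n-1}).$$

The formal codegrees are the Schur elements of this algebra. Since $q+q^{-1}=3$, those of the two-dimensional representations are [GP00, Theorem 8.3.4]
$$f_j=n\,\frac{3-\xi_j}{2-\xi_j},\qquad \xi_j=2\cos\frac{2\pi j}{n},\quad 1\le j<\frac n2.$$
All dimensions lie in $\mathbb Q(\sqrt5)$. Hence so does $\xi_1$, which leaves $n\in\{4,5,6,10\}$.

For $n=4$ we have $D=15q^2$ and $f_1=6$. For $n=6$ we have $D=40q^3$ and $f_1=12$. In neither case is $D/f_1$ an algebraic integer.

For $n=5$ or $10$, choose $j$ with $\xi_j=\phi^{-1}$. Then $3-\xi_j$ has norm $11$ and $2-\xi_j$ has norm $5$. So $f_j$ is divisible by exactly one of the two primes of $\mathbb Q(\sqrt5)$ above $11$, and its ideal is not Galois invariant. □

*Proof of Theorem 1.3.* Suppose that the girth is $2n$ with $n\ge3$.

If $n$ is odd, choose a relator with both ends in $\mathcal A$. Lemma 3.2 gives a relation $(eb)^n$, where $e$ and $b$ are both Fibonacci. The girth of $\langle e\rangle$ and $\langle b\rangle$ cannot be smaller than that of $\mathcal A$ and $\mathcal B$, so it equals $2n$. Proposition 4.1 gives $n=3$.

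Now let $n$ be even. We claim that some relation has only invertible $\mathcal B$-letters. If a relation has a non-invertible $\mathcal B$-letter, choose a relator ending in that letter. It begins in $\mathcal A$, so Lemma 3.2 gives a relation $(eb)^n$ with $e$ Fibonacci and $\langle b\rangle$ of rank two. By Proposition 4.1, $b$ is not Fibonacci, so it is invertible. This proves the claim. In particular, $\mathcal B$ has a nontrivial invertible object.

Finally, suppose $n\ge6$. Lemma 3.3 gives Fibonacci objects $\tau$ and $\sigma=gc\bar g$ such that $(\tau\sigma)^{n/2}$ contains $1$. No smaller power of $\tau\sigma$ does, since $(\tau\sigma)^k$ is a word of length $4k$ in $\mathcal A$ and $\mathcal B$. So $\langle\tau\rangle$ and $\langle\sigma\rangle$ have girth $n$, and Proposition 4.1 gives $n=6$. □

*Remark.* Theorem 1.3 applies to the representation category of any compact quantum group. Consider two Hopf \*-subalgebras of its function algebra, one of which has no nontrivial group-like elements. They are free with respect to the Haar state as soon as all alternating products of at most twelve nontrivial irreducible characters have integral zero.

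## 5. Long relations

We now show that invertible objects on both sides always allow long relations. The idea is to glue $\mathcal A$ and $\mathcal B$ to a finite group along two cyclic subgroups. We use the hyperfinite factor $R$ to get positivity, and a van Kampen style argument to exclude short relations.

We need two facts about $R$. Every unitary fusion category is equivalent to a subcategory of the $R$–$R$ bimodules [HY00]. Two elements of $\operatorname{Out}(R)$ with the same finite order and the same obstruction are conjugate [Con77].

**Proposition 5.1.** *Let $\mathcal A$ and $\mathcal B$ be unitary fusion categories, each with a nontrivial invertible object. For every $L$ they have a composition of finite girth greater than $L$.*

*Proof.* Choose invertible objects $s\in\mathcal A$ and $t\in\mathcal B$ of prime order. They generate cyclic groups $S$ and $T$, and subcategories $\mathcal S=\mathrm{Vec}^{\omega_S}(S)$ and $\mathcal T=\mathrm{Vec}^{\omega_T}(T)$.

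The group $S*T$ is residually finite. So it has a finite quotient $\Gamma$ in which every nonempty reduced word of length at most $L$ is nontrivial, and through which the map $S*T\to S\times T$ factors. Let $\omega$ be the pullback of $\omega_S\,\omega_T$ to $\Gamma$, and put $\mathcal G=\mathrm{Vec}^\omega(\Gamma)$.

Realize $\mathcal A$, $\mathcal G$ and $\mathcal B$ as categories of $R$–$R$ bimodules. Invertible bimodules of finite order come from automorphisms. After conjugating $\mathcal A$ and $\mathcal B$ by automorphisms, we may therefore assume that $\mathcal S$ and $\mathcal T$ are the corresponding subcategories of $\mathcal G$.

Define a category as follows.

- Its objects are formal strings of nontrivial simple objects of $\mathcal A$, $\mathcal G$ and $\mathcal B$. The two copies of $\mathcal S$ are identified, as are the two copies of $\mathcal T$, and no other identifications are made.
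- Its morphisms are the bimodule maps spanned by planar diagrams in which each coupon is a morphism of $\mathcal A$, of $\mathcal G$, or of $\mathcal B$.

This category has duals, is closed under adjoints, and has finite dimensional Hom spaces and a simple unit. Completing under sums and summands gives a unitary tensor category. It contains $\mathcal A$ and $\mathcal B$ as full subcategories and is generated by them. Its girth is finite, because $st$ has finite order in $\Gamma$.

Suppose that the girth is at most $L$. By Lemma 2.1, there is a nonzero diagram in a disc whose boundary is a cyclically alternating word $w$ of length at most $L$. Colour red a thin neighbourhood of the $\mathcal A$-coupons, of the $\mathcal A$-strands not in $\mathcal S$, and of the boundary points labelled by $\mathcal A$-letters. Colour blue the corresponding set for $\mathcal B$, and leave the rest white. Only $\mathcal S$-strands cross from red to white, and only $\mathcal T$-strands cross from blue to white. Each red or blue interval of the boundary circle contains exactly one letter of $w$.

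First we remove the closed curves separating the colours. An innermost such curve bounds a disc of a single colour, whose legs all lie in $\mathcal S$ or all lie in $\mathcal T$. Since $\mathcal S$ and $\mathcal T$ are full subcategories, the contents of this disc evaluate to a morphism of $\mathcal S$ or $\mathcal T$. So the disc can be given the surrounding colour. After repeating this, only arcs remain. They cut the disc into regions whose adjacency graph is a tree.

A red leaf of the tree gives a nonzero morphism in $\mathcal A$ between a single letter of $w$ and an object of $\mathcal S$. That letter then lies in $\mathcal S$, and we recolour the region white. We treat blue leaves in the same way, and continue for as long as possible.

If the whole disc becomes white, then $w$ is a reduced word in $S*T$ that is trivial in $\Gamma$. This contradicts the choice of $\Gamma$.

Otherwise there is a white leaf, adjacent to a red region, say. Its boundary interval lies between $\mathcal A$-letters of $w$. So it carries a nonempty reduced word $v$ in $S*T$ that begins and ends in $T$ and is shorter than $w$. The leaf gives a nonzero morphism in $\mathcal G$ between $v$ and an object of $\mathcal S$. Thus $vs'$ is trivial in $\Gamma$ for some $s'\in S$, which is again a contradiction. □

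*Proof of Theorem 1.1.* If one of the two categories has no nontrivial invertible object, then by Theorem 1.3 every non-free composition has girth at most 12. Otherwise, Proposition 5.1 gives arbitrarily large finite girths. Now apply Lemma 2.3. The even part of $A_m$ contains a nontrivial invertible object exactly when $m$ is odd. □

## 6. Uniqueness of compositions

So far we have mostly studied fusion rules. To classify compositions we must also show that commuting objects cannot commute in a twisted way.

### 6.1. Commuting subcategories

Call $\mathcal A$ *perfect* if it is generated by the objects $\bar aa$ with $a$ simple. Simple non-pointed categories are perfect, and they have no nontrivial invertible objects.

A *grading* of $\mathcal A$ is a map $a\mapsto u_a$ from simple objects to a group, such that $u_c=u_au_{a'}$ whenever $c\subset aa'$. It is trivial on the summands of $\bar aa$, so every grading of a perfect category is trivial.

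A *half-braiding* of an object $y$ with $\mathcal A$ is a natural family of isomorphisms $\beta_a:ay\to ya$, for $a\in\mathcal A$, satisfying $\beta_{aa'}=(\beta_a\otimes1)(1\otimes\beta_{a'})$.

**Lemma 6.1.** *Suppose that $\mathcal A$ is perfect, that $\mathcal A\cap\mathcal B$ is trivial, and that $ab\cong ba$ for all simple $a\in\mathcal A$ and $b\in\mathcal B$. Suppose also that $\mathcal B$ is generated by objects admitting half-braidings with $\mathcal A$. Then every object of $\mathcal B$ has exactly one half-braiding with $\mathcal A$, and the two categories generate $\mathcal A\boxtimes\mathcal B$.*

*Proof.* Since $\operatorname{Hom}(ab,a'b')\cong\operatorname{Hom}(\bar a'a,b'\bar b)$, the objects $ab$ are simple and pairwise non-isomorphic. Fix isomorphisms $t_{a,b}:ab\to ba$.

Let $\beta$ be a half-braiding on $y=\bigoplus_b H_b\otimes b$, where the $H_b$ are multiplicity spaces. For simple $a$ it has the form
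$$\beta_a=\bigoplus_b u_{a,b}\otimes t_{a,b},\qquad u_{a,b}\in GL(H_b).$$
If $c\subset aa'$, naturality and multiplicativity show that $u_{c,b}$ is a scalar multiple of $u_{a,b}u_{a',b}$. So $a\mapsto u_{a,b}$ is a grading of $\mathcal A$ by $PGL(H_b)$, and hence each $u_{a,b}$ is a scalar. Thus $\beta$ is a direct sum of half-braidings on the simple summands of $y$.

Half-braidings pass to tensor products and duals, so every simple object of $\mathcal B$ has one. Two half-braidings on a simple object differ by a grading of $\mathcal A$ by $\mathbb C^\times$, so they agree. It follows that every object of $\mathcal B$ has a unique half-braiding, and that these are compatible with tensor products and with all morphisms of $\mathcal B$. They are unitary, because $(\beta_a^*)^{-1}$ is also a half-braiding.

These half-braidings make $a\boxtimes b\mapsto ab$ into a unitary tensor functor. It is fully faithful by the first paragraph. □

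*Proof of Theorem 1.4.* By Theorem 1.3 the girth is $2$, $4$ or $\infty$. Girth 2 means that $\mathcal A\cap\mathcal B$ is nontrivial, and then $\mathcal A=\mathcal B$. Infinite girth gives the free product.

Suppose that the girth is 4, and take a relator $x_0x_1$ with $x_0\in\mathcal A$. By simplicity, $\langle\bar x_0x_0\rangle=\mathcal A$ and $\langle x_1\bar x_1\rangle=\mathcal B$. Let $a\in\mathcal A$ and $b\in\mathcal B$ be any letters. Applying Lemma 3.1 at the two ends, in either order, shows that $ab$ is a relator whose relation is symmetric at both $0$ and $1$. That relation is $ab\bar a\bar b$, so $ab\cong ba$.

Fix a letter $b\in\mathcal B$. The functors $-\otimes b$ and $b\otimes-$ are fully faithful on $\mathcal A$ and have the same essential image. So there are a functor $\Phi:\mathcal A\to\mathcal A$ and natural isomorphisms $t_a:ab\to b\,\Phi(a)$. There is a unique monoidal structure on $\Phi$ that makes $t$ multiplicative in $a$.

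Bending the two $b$-strands of $t_a^{-1}$ gives a natural, multiplicative family $t'_a:\Phi(a)\bar b\to\bar ba$. For simple $a$ this is a nonzero map between simple objects, so it is invertible. Then $(1\otimes t'_a)(t_a\otimes1)$ is a half-braiding on $b\bar b$. Since $b\bar b$ generates $\mathcal B$, Lemma 6.1 applies. □

**Corollary 6.2.** *In a unitary fusion category, distinct simple subcategories $\mathcal A_1,\dots,\mathcal A_r$, none of them pointed or Fibonacci, generate $\mathcal A_1\boxtimes\cdots\boxtimes\mathcal A_r$. The $\mathcal A_i$ are the only simple subcategories of this product.*

*Proof.* For the last statement, a nontrivial simple object $x$ of the product has a nontrivial component $x_i$ in some factor. Then $\bar xx$ contains $\bar x_ix_i$, which generates $\mathcal A_i$.

For the first statement, note that a free product of nontrivial categories has infinitely many simple objects. So by Theorem 1.4 each pair generates its Deligne product. Induct on $r$, applying Lemma 6.1 to $\mathcal A_r$ and $\mathcal A_1\boxtimes\cdots\boxtimes\mathcal A_{r-1}$. These intersect trivially by the first paragraph. □

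*Example.* Let $G$ and $H$ be non-isomorphic nonabelian finite simple groups, and suppose that $P=N\rtimes G=M^H$ for outer actions. The inner categories are $\mathrm{Rep}(G)$ and $\mathrm{Rep}(H)$, which are simple. So there are exactly two compositions, in contrast with the inclusions $R^G\subset R\subset R\rtimes H$ of [BH96].

### 6.2. The Jones subfactors

Let $\mathcal A$ be the even part of $A_n$, where $n\ge4$ is even or infinite, and write its Q-system as $Q=1\oplus W$. The simple objects of $\mathcal A$ have distinct dimensions. The square of each nontrivial one contains $W$, so $\mathcal A$ is simple and non-pointed. It is Fibonacci only when $n=4$.

The Q-system structure on $1\oplus W$ is unique up to isomorphism. Indeed, it consists of a pairing $W^2\to1$ and a vertex $W^2\to W$, each lying in a one-dimensional space, and associativity determines them up to rescaling $W$.

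It follows that every unitary autoequivalence of $\mathcal A$ is isomorphic to the identity. Such a functor preserves $Q$ up to isomorphism, and all morphisms between powers of $Q$ are built from the structure maps of $Q$, because the planar algebra is Temperley-Lieb.

**Lemma 6.3.** *Let $n\ne4$. Suppose that $\mathcal C$ is generated by $\mathcal A$ and an invertible object $g$ of order $k$. Suppose that the conjugates $g^j\mathcal A\bar g^j$ consist of $r$ distinct subcategories, which generate their Deligne product $\mathcal D$. Then $\mathcal C\cong\mathcal A^{\boxtimes r}\rtimes_\omega\mathbb Z/k$, where $\omega$ is the associator of $\langle g\rangle$.*

*Proof.* The category $\mathcal D$ has no nontrivial invertible objects, so $\mathcal C=\bigoplus_{j\in\mathbb Z/k}\mathcal Dg^j$. The isomorphisms
$$(xg^i)(yg^j)\cong x\,(g^iy\bar g^i)\,g^{i+j}$$
identify $\mathcal C$ with the crossed product for the conjugation action of $\langle g\rangle$ on $\mathcal D$.

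An autoequivalence of $\mathcal D$ permutes the factors, since they are its only simple subcategories. By uniqueness of the half-braidings in Lemma 6.1, it is determined by its restrictions to the factors. Since $\mathcal A$ has no nontrivial autoequivalences, it is determined by the permutation alone.

The identity functor of $\mathcal D$ has no nontrivial monoidal automorphisms, because $\mathcal D$ is perfect. So the whole action is determined by the permutation that $g$ induces, and this is an $r$-cycle. □

*Proof of Theorem 1.5.* For (1), Theorem 1.4 shows that the inner categories are free, generate their Deligne product, or coincide. The first two cases give the free composition and the tensor product.

If the inner categories coincide, then comparing ranks and dimensions shows that $m=n$, that the indices agree, and that $Q_1\cong Q_2$ as objects. Hence $Q_1\cong Q_2$ as Q-systems. So $M$ is the basic construction of $N\subset P$, and we obtain the 2-cabled Temperley-Lieb planar algebra.

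The three cases are distinct. The cabled planar algebra is reducible, while the other two are irreducible, with 2-box spaces of dimensions 3 and 4.

For (2), the inner category of $A_3$ is $\langle g\rangle=\mathrm{Vec}(\mathbb Z/2)$, with trivial associator. The category $\mathcal A$ contains no Fibonacci object and does not contain $g$. By Theorem 1.3 the girth is $4$, $8$ or $\infty$, and infinite girth gives the free product.

If the girth is 4, then $g\mathcal Ag$ meets $\mathcal A$ nontrivially, so it equals $\mathcal A$. Lemma 6.3 with $r=1$ gives $\mathcal A\boxtimes\mathrm{Vec}(\mathbb Z/2)$.

If the girth is 8, then $g\mathcal Ag\ne\mathcal A$. A relation of length 8 is a word of length 4 in $\mathcal A$ and $g\mathcal Ag$ that contains $1$, so these two categories are not free. By Theorem 1.4 they generate their Deligne product, and Lemma 6.3 with $r=2$ gives $(\mathcal A\boxtimes\mathcal A)\rtimes\mathbb Z/2$.

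All three categories exist. In the two non-free cases the words $(Wg)^2$ and $(Wg)^4$, respectively, are relations. So the three standard invariants are distinguished by the dimensions of their 2-box and 4-box spaces. □

### 6.3. Generators of small dimension

*Proof of Theorem 1.6.* Let $X$ generate $\mathcal C$ and have dimension $2\cos(\pi/h)$. The subfactor planar algebra of $X$ has index less than 4. Its principal graph is $A_{h-1}$, the only simply laced Dynkin diagram with the odd Coxeter number $h$. Thus $\langle X\bar X\rangle\cong\mathcal A$.

The last vertex of $A_{h-1}$ is at odd depth and has dimension 1. It gives an invertible object $g$ with $X\in\mathcal Ag$, so $\mathcal A$ and $g$ generate $\mathcal C$. Let $k$ be the order of $g$. The number $r$ of distinct conjugates $g^j\mathcal A\bar g^j$ divides $k$. By Corollary 6.2 these conjugates generate their Deligne product, and Lemma 6.3 gives the stated form of $\mathcal C$.

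Conversely, $\mathcal A$ contains a simple object $V$ of dimension $2\cos(\pi/h)$. In any of the listed crossed products, place $V$ in the first factor and put $X=Vg$. Then $X\bar X=V\bar V$ generates that factor. So $\langle X\rangle$ contains $V$, hence $g$, and hence the whole category. □
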